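\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,bm,enumerate,hyperref}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{innerassumption}{Assumption}
\newenvironment{assumption}[1]{\renewcommand\theinnerassumption{#1}\innerassumption}{\endinnerassumption}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\cP}{\mathcal P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\dd}{\mathsf d}
\newcommand{\bx}{\bm x}
\newcommand{\bX}{\bm X}
\newcommand{\hb}{\widehat b}
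\newcommand{\tb}{\widetilde b}
\newcommand{\hX}{\widehat X}
\newcommand{\hm}{\widehat m}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}

\title[A central limit theorem for mean field games]{A central limit theorem for mean field games,\\ with and without the master equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the fluctuations of closed-loop Nash equilibria of $n$-player stochastic differential games with common noise around their mean field limit. Delarue, Lacker and Ramanan proved a central limit theorem (CLT) when the master equation has a classical solution with many additional derivatives, their number growing with the dimension $d$. We first remove all of this additional regularity, and obtain convergence for every square-integrable functional of the paths and in Sobolev spaces of every order below $-d/2$, which is optimal. We then dispense with the master equation. For bounded data with one derivative in the measure, a law of large numbers that is Lipschitz-stable near the equilibrium implies the CLT, even if it comes with no rate. This covers monotone games with no classical solution of the master equation, and some games with multiple equilibria from other initial laws. Stability cannot be replaced by uniqueness: we construct a smooth game with a unique equilibrium from every initial condition for which the law of large numbers holds and the CLT fails.
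\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\textit{Finite games and mean field games.}
Mean field games (MFGs) \cite{LL,HMC} arise as limits of symmetric games with a large number $n$ of players. Here the state of player $i$ solves
\[
dX^i_t=b\big(X^i_t,m^n_t,\alpha^i(t,\bX_t)\big)dt+\sigma dB^i_t+\sigma_0dW_t,\qquad m^n_t=\frac1n\sum_{j=1}^n\delta_{X^j_t},
\]
and the feedbacks $\alpha^i$ form a Nash equilibrium. The law of large numbers (LLN) says that $m^n_t$ converges to an equilibrium $\mu_t$ of the MFG. It has been derived from a classical solution $U$ of the master equation \cite{CDLL,CD}, from a Lipschitz solution \cite{MZ}, and, in a weak form, by compactness \cite{Lacker}. For very regular $U$, sharp rates of propagation of chaos are given in \cite{AL}.

Less is known about the fluctuations $\sqrt n(m^n_t-\mu_t)$. Finite state spaces are treated in \cite{BC,CP}. For diffusions the reference result is that of Delarue, Lacker and Ramanan \cite[Theorem 3.2]{DLR}, and we know of no later improvement. It assumes a classical solution $U$. With $\lambda_d=\lfloor d/2\rfloor+1$, it further requires $5+2\lambda_d$ bounded derivatives of $D_xU$ and of the optimal drift, Lipschitz second derivatives of both in the measure, and more than $12\lambda_d$ moments. The convergence takes place in a weighted Sobolev space of order $-(2+2\lambda_d)$.

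\medskip
\textit{Main results.}
\begin{enumerate}
\item In the setting of \cite{DLR}, no additional regularity of $U$ is needed, and first-order conditions on the drift suffice (Theorem \ref{th:classical}). The CLT holds for all square-integrable functionals of the paths, and uniformly in time in every Sobolev space of order less than $-d/2$. Both the range of test functions and the range of orders are the largest in which the statement makes sense.
\item The master equation is not needed (Theorem \ref{th:main}). Suppose that games started near $\mu$ stay near $\mu$, up to a Lipschitz factor and an error that tends to zero at an unspecified rate. For bounded data with one derivative in the measure, this implies the CLT. Any moment of positive order suffices. The stability hypothesis holds under Lasry--Lions monotonicity, and whenever the MFG has a Lipschitz value function (Theorem \ref{th:criteria}).
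\item One might hope that uniqueness of the equilibrium, or the LLN itself, suffices when the data are smooth. This is false (Theorem \ref{th:examples}).
\end{enumerate}

\textit{Strategy of proof.}
We compare the Nash equilibrium with $n$ conditionally independent copies of the MFG equilibrium. Suppose that the relative entropy of the two systems stays bounded, and that their drifts differ by a linear statistic of $m^n_t$, up to $o(n^{-1/2})$. Then tightness passes from one system to the other, and the martingale CLT identifies the limit. The use of Girsanov's theorem for CLTs on path space goes back to Sznitman \cite{Sz} and Shiga and Tanaka \cite{ST}; see \cite{BW} for a common factor. Entropy bounds are used for related purposes in \cite{JW,WZZ,SY}, and nonlinear statistics are studied by Jourdain and Tse \cite{JT}.

The main work is to linearize the Nash drift when $U$ is not available. We replace $U$ by a function that is affine in the measure, whose slope solves a Riccati equation along the one equilibrium $\mu$. This function solves the Nash system up to an error $o(\dd(m^n_t,\mu_t))$, where $\dd$ is the bounded Lipschitz distance. We use this three times. At macroscopic distances, it shows that the Riccati equation does not blow up. At intermediate distances, it turns the qualitative LLN into one with a polynomial rate. At the scale $n^{-1/2}$, together with the entropy inequality, it gives the linearization. The underlying energy estimate is adapted from \cite{CDLL,CD,DLR}, and the iteration over short time intervals from \cite{MZ}. Linearly stable equilibria were introduced in \cite{BrC}, and localization near them gives sharp rates in mean field control \cite{CJMS}.

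\medskip
\textit{Required assumptions and limitations.}
As in \cite{DLR}, $\sigma$ is invertible and the $n$-player Nash system is assumed to have a classical solution. Theorem \ref{th:main} needs bounded data, so it complements Theorem \ref{th:classical} without containing it. We give no rate in the CLT. We show that the stability hypothesis cannot be dropped, but not that it is necessary in every game.

\medskip
\textit{Organization of the paper.}
Section \ref{se:setting} describes the games and the assumptions, and Section \ref{se:statements} states the results. Section \ref{se:estimates} contains the main estimates. The CLTs are proved in Section \ref{se:CLT} and the stability criteria in Section \ref{se:criteria}. Section \ref{se:examples} is devoted to examples.

\section{Nash systems and mean field equilibria}\label{se:setting}

\subsection{Notation}
Let $\mathcal C^d=C([0,T];\R^d)$, $\la m,\phi\ra=\int\phi\,dm$ and $m^n_{\bx}=\frac1n\sum_i\delta_{x_i}$. We write $\cP$ for the probability measures on $\R^d$, and $(\cP^1,\cW_1)$ for the Wasserstein space of order one. On $\cP$ we use
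\[
\dd(m,m')=\inf\big\{\E[|\xi-\xi'|\wedge1]:\xi\sim m,\ \xi'\sim m'\big\}.
\]
The norms of $L^p(\Omega)$ and $W^{k,\infty}$ are $\|\cdot\|_p$ and $\|\cdot\|_{k,\infty}$. Note that $|\la m-m',\phi\ra|\le C\|\phi\|_{1,\infty}\dd(m,m')$. A \emph{modulus} is a bounded, continuous, nondecreasing function that vanishes at $0$.

For $q>0$ and $\alpha\ge0$, let $\cH^{-q,\alpha}$ be the Hilbert space of distributions $S$ such that $(1+|x|^2)^{\alpha/2}S\in H^{-q}(\R^d)$. For integer $q$ these are the spaces of \cite{DLR}, up to equivalent norms.

\subsection{Derivatives in the measure}
The flat derivative $\delta F$ of a function $F$ of $m$ is defined by
\[
F(m')-F(m)=\int_0^1\big\la m'-m,\delta F(m+\lambda(m'-m),\cdot)\big\ra d\lambda,\qquad \la m,\delta F(m,\cdot)\ra=0,
\]
and $D_mF(m,v)=D_v\delta F(m,v)$. Let $\bm\xi=(\xi_1,\dots,\xi_n)$ be an i.i.d.\ sample from $m$. We call $F(x,m,y)$ \emph{nearly unbiased} if, for every $R$,
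\begin{equation}\label{eq:bias}
\sup_{x,\,m,\,|y|\le R}\big|\E F(x,m^n_{\bm\xi},y)-F(x,m,y)\big|=o(n^{-1/2}).
\end{equation}
This concerns the data only. A bias of larger order would shift the fluctuations even for uncontrolled particles.

To check \eqref{eq:bias}, let $\bm\xi'$ be $\bm\xi$ with $\xi_1$ replaced by an independent copy $\xi_1'$. Put $m_\lambda=m+\lambda(m^n_{\bm\xi}-m)$, define $m'_\lambda$ likewise, and let $\Theta(\nu)=\delta F(\nu,\xi_1)-\delta F(\nu,\xi_1')$. By exchangeability,
\begin{equation}\label{eq:swap}
\E F(m^n_{\bm\xi})-F(m)=\int_0^1\E\,\Theta(m_\lambda)\,d\lambda=\frac12\int_0^1\E\big[\Theta(m_\lambda)-\Theta(m'_\lambda)\big]d\lambda .
\end{equation}
So \eqref{eq:bias} holds if $\delta F$ is uniformly H\"older in $m$ for the total variation distance, with exponent greater than $1/2$. This is the condition of \cite{JT}, and it holds if $\delta^2F$ is bounded. By Taylor's formula, \eqref{eq:bias} also holds for $F=\Phi(x,\la m,k\ra,y)$, if $k$ is bounded and $\Phi$ has a bounded, uniformly continuous derivative in its second variable.

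\subsection{The $n$-player game}
The Brownian motions $W,B^1,B^2,\dots$ and the initial states $X^1_0,X^2_0,\dots$ are independent, and each $X^i_0$ has law $\mu_0$. Player $i$ minimizes $\E[\int_0^Tf(X^i_t,m^n_t,\alpha^i_t)dt+g(X^i_T,m^n_T)]$. Let
\[
H(x,m,y)=\inf_a\big[b(x,m,a)\cdot y+f(x,m,a)\big].
\]
We assume that the infimum is attained, and write $\hb(x,m,y)$ and $\widehat f(x,m,y)$ for the values of $b$ and $f$ at a measurable minimizer. The Nash system is
\begin{multline}\label{eq:Nash}
\partial_tv^{n,i}+H(x_i,m^n_{\bx},D_{x_i}v^{n,i})+\sum_{j\ne i}D_{x_j}v^{n,i}\cdot\hb(x_j,m^n_{\bx},D_{x_j}v^{n,j})\\
+\frac12\sum_j\Tr[\sigma\sigma^\top D^2_{x_jx_j}v^{n,i}]+\frac12\sum_{j,k}\Tr[\sigma_0\sigma_0^\top D^2_{x_jx_k}v^{n,i}]=0,
\end{multline}
with $v^{n,i}(T,\bx)=g(x_i,m^n_{\bx})$. The equilibrium states $\bX=(X^1,\dots,X^n)$ solve
\begin{equation}\label{eq:X}
dX^i_t=b^i_tdt+\sigma dB^i_t+\sigma_0dW_t,\qquad b^i_t=\hb(X^i_t,m^n_t,Z^i_t),\qquad Z^i_t=D_{x_i}v^{n,i}(t,\bX_t).
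\end{equation}
Under our assumptions this equation has a unique strong solution. By It\^o's formula,
\begin{equation}\label{eq:Y}
dv^{n,i}(t,\bX_t)=\big[Z^i_t\cdot b^i_t-H(X^i_t,m^n_t,Z^i_t)\big]dt+Z^i_t\cdot\sigma dB^i_t+dN^i_t,
\end{equation}
where $N^i$ is a continuous local martingale orthogonal to $B^i$.

\subsection{The mean field game and the master equation}
A \emph{field} is a Borel function of time $t$, of the path $w$ of $W$, and possibly of space variables, which depends on $w$ only through $w|_{[0,t]}$. We often omit $w$, and bounds on fields are uniform in $(t,w)$. Under $\E_{s,w}$, the path $W$ equals $w$ on $[0,s]$ and has Brownian increments afterwards. For a field $\Phi$ on $(\R^d)^k$, put
\[
(P_{s,t}\Phi_t)(w,z)=\E_{s,w}\Big[\Phi_t\Big(W,\big(z_l+\sigma(B^l_t-B^l_s)+\sigma_0(W_t-W_s)\big)_{l\le k}\Big)\Big].
\]
These operators do not increase the $W^{j,\infty}$ norms. Since $\sigma$ will be invertible,
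\begin{equation}\label{eq:smooth}
\|P_{s,t}\Phi_t(w)\|_{j+1,\infty}\le C(t-s)^{-1/2}\,\E_{s,w}\|\Phi_t\|_{j,\infty}.
\end{equation}

An \emph{equilibrium} of the MFG from $(0,\mu_0)$ is a pair of fields $(\mu_t,u_t)$, with $u$ bounded in $W^{2,\infty}(\R^d)$, that satisfies the following for every $w$. First, $u$ solves the Hamilton--Jacobi equation in mild form,
\begin{equation}\label{eq:HJ}
u_s=P_{s,T}\,g(\cdot,\mu_T)+\int_s^TP_{s,t}H(\cdot,\mu_t,Du_t)\,dt .
\end{equation}
Second, $\mu_t(w)$ is the time-$t$ marginal of the law $\mu(w)$ on $\mathcal C^d$ of the solution to
\begin{equation}\label{eq:MKV}
X_t=X_0+\int_0^t\beta_r(w,X_r)dr+\sigma B_t+\sigma_0w_t,\qquad X_0\sim\mu_0,
\end{equation}
where $\beta_t(x)=\hb(x,\mu_t,Du_t(x))$. Equilibria from any $(s,m)$ are defined in the same way on $[s,T]$.

The master equation is the following equation for $U(t,x,m)$, in which $\Sigma=\sigma\sigma^\top+\sigma_0\sigma_0^\top$ and $\tb(t,x,m)=\hb(x,m,D_xU(t,x,m))$:
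\begin{multline*}
\partial_tU+H(x,m,D_xU)+\tfrac12\Tr[\Sigma D^2_xU]+\tfrac12\iint\Tr[\sigma_0\sigma_0^\top D^2_mU]\,dm\,dm\\
+\int\Big(\tb(t,v,m)\cdot D_mU+\tfrac12\Tr[\Sigma D_vD_mU]+\Tr[\sigma_0\sigma_0^\top D_xD_mU]\Big)m(dv)=0,
\end{multline*}
with $U(T,\cdot,\cdot)=g$. When we assume that it has a classical solution, we follow \cite{DLR} and define $\mu$ by \eqref{eq:MKV} with $\beta_t(x)=\tb(t,x,\mu_t)$.

\subsection{Assumptions}
The first assumption is always in force.

\begin{assumption}{N}
The matrix $\sigma$ is invertible, $\hb$ is Lipschitz in $y$ uniformly in $(x,m)$, and $\mu_0$ has a finite moment of some order $p'>0$. For each $n$, the system \eqref{eq:Nash} has a classical solution of at most quadratic growth, whose gradient has at most linear growth.
\end{assumption}

When the data are regular and $H$ is Lipschitz in $y$, solvability of \eqref{eq:Nash} is classical; see \cite{CDLL,CD} and the discussion in \cite[Section 2.5]{DLR}. Together with Assumption N, the next assumption amounts to Assumption A of \cite{DLR} with $p^*=1$, and either their Assumption B or B$'$.

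\begin{assumption}{M}
We have $p'>4$, and $\hb$ is Lipschitz on $\R^d\times(\cP^1,\cW_1)\times\R^d$. The master equation has a classical solution $U$ on $[0,T]\times\R^d\times\cP^1$, with continuous derivatives $\partial_tU$, $D_xU$, $D^2_xU$, $D_mU$, $D_vD_mU$, $D_xD_mU$ and $D^2_mU$. The functions $D_xU$, $D_mU$, $D_xD_mU$ and $D^2_mU$ are bounded, and $D_xU$ is Lipschitz in $(x,m)$ uniformly in $t$. Finally, one of the following holds:
\begin{enumerate}[(i)]
\item $\widehat f$ is uniformly Lipschitz in $y$;
\item $U$ and the $v^{n,i}$ are uniformly bounded, and $|\widehat f(x,m,y)-\widehat f(x,m,y')|\le C(1+|y|+|y'|)|y-y'|$.
\end{enumerate}
\end{assumption}

Under Assumptions N and M, \cite[Theorems 4.2 and 4.6]{DLR} give, for large $n$,
\begin{equation}\label{eq:DLR}
\frac1n\sum_{i=1}^n\E\int_0^T|Z^i_t-D_xU(t,X^i_t,m^n_t)|^2dt\le\frac C{n^2}.
\end{equation}
The proof there is conditional on the state at the initial time, and does not use the independence of the $X^i_0$.

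The last two assumptions are used in place of Assumption M.

\begin{assumption}{D}
For $F\in\{\hb,H,g\}$, defined for all $m\in\cP$, the derivative $\delta F$ exists and $F$ is nearly unbiased. On each set $\{|y|\le R\}$, the functions $F$ and $\delta F$ and their first derivatives in the Euclidean variables are bounded and uniformly continuous, the metric on $\cP$ being $\dd$. The same holds for the second derivatives of $g$ and $\delta g$ in the Euclidean variables.
\end{assumption}

Write $\E_{s,w,\bx}$ and $\PP_{s,w,\bx}$ when \eqref{eq:X} is started from $\bX_s=\bx$ and $W=w$ on $[0,s]$. Given an equilibrium $(\mu,u)$ from $(0,\mu_0)$, put $\dd_t=\dd(m^n_t,\mu_t)$.

\begin{assumption}{S}
There are $L<\infty$ and $\eps_n\to0$ such that, for all $n$, $w$, $\bx$ and $s\le t$,
\[
\E_{s,w,\bx}[\dd_t^2]^{1/2}\le L\,\dd(m^n_{\bx},\mu_s(w))+\eps_n .
\]
\end{assumption}

Since $\dd\le1$, this constrains only the games started within distance $1/L$ of $\mu$.

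\section{Statements of main results}\label{se:statements}

\subsection{The Gaussian limit}
A \emph{kernel} is an $\R^d$-valued field $G_t(x,v)$ such that $\la\mu_t,G_t(x,\cdot)\ra=0$ and, almost surely, $\sup_t\int\sup_x|G_t(x,v)|^2\mu_t(dv)<\infty$. Fix $w$. Every $\psi$ in the space $L^2_0(\mu)$ of centered square-integrable functionals of the solution $X$ of \eqref{eq:MKV} has a representation
\begin{equation}\label{eq:rep}
\psi(X)=\psi_0(X_0)+\int_0^Th_t(X)\cdot\sigma dB_t .
\end{equation}
Define an operator on $L^2_0(\mu)$ by
\[
\cV\psi(v)=\int_0^T\!\!\int_{\mathcal C^d}h_t(x)\cdot G_t(x_t,v_t)\,\mu(dx)\,dt,\qquad v\in\mathcal C^d .
\]
By Lemma \ref{le:volterra}, $I-\cV$ is invertible. Let $S^n=\sqrt n(\frac1n\sum_i\delta_{X^i}-\mu)$, a signed measure on $\mathcal C^d$, and let $S^n_t$ be its marginals.

\begin{definition}\label{def:CLT}
We say that \emph{the CLT holds with kernel $G$} if both of the following are true.
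\begin{enumerate}[(i)]
\item For every Borel $\phi:\mathcal C^d\to\R$ such that $\la\mu,\phi^2\ra<\infty$ almost surely,
\[
\E\big[e^{\mathrm i\la S^n,\phi\ra}\,\big|\,W\big]\to\exp\Big(-\tfrac12\big\|(I-\cV)^{-1}(\phi-\la\mu,\phi\ra)\big\|^2_{L^2(\mu)}\Big)\quad\text{in probability}.
\]
\item For all $q>d/2$ and $0\le2\alpha<p'$, the processes $(S^n_t)_{t\le T}$ converge in law in $C([0,T];\cH^{-q,\alpha})$, jointly with $W$, to the conditionally Gaussian process determined by (i).
\end{enumerate}
\end{definition}

The range $q>d/2$ is optimal. For $t>0$ the measure $S^n_t$ has atoms, so by Wiener's theorem it does not belong to $\cH^{-d/2,\alpha}$.

\begin{remark}
The limit $S$ solves the SPDE of \cite{DLR}, written in the frame that moves with the common noise. Indeed, given $W$, the map $\psi\mapsto\la S,\psi-\cV\psi\ra$ is an isonormal process. Take $\varphi\in C_c^\infty$, $\varphi_t=\varphi(\cdot-\sigma_0W_t)$ and $\psi=\int_0^tD\varphi_r(X_r)\cdot\sigma dB_r$. It\^o's formula gives
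\[
\la S_t,\varphi_t\ra=\la S_0,\varphi\ra+\int_0^t\Big\la S_r,\ \beta_r\cdot D\varphi_r+\tfrac12\Tr[\sigma\sigma^\top D^2\varphi_r]+\int D\varphi_r(x)\cdot G_r(x,\cdot)\mu_r(dx)\Big\ra dr+M_t .
\]
Given $W$, the process $M$ is a Gaussian martingale with bracket $\int_0^t\la\mu_r,|\sigma^\top D\varphi_r|^2\ra dr$. It is independent of $\la S_0,\varphi\ra$, whose variance is $\Var\varphi(X_0)$.
\end{remark}

\subsection{Central limit theorems}

\begin{theorem}\label{th:classical}
Let Assumptions N and M hold. Suppose that $D_y\hb$ and $\delta\hb$ exist and are jointly continuous, and that $\hb$ is nearly unbiased. Then the CLT holds with kernel $G_t(x,v)=\delta\tb(t,x,\mu_t,v)$.
\end{theorem}

The conditions on $\hb$ follow from Assumption C of \cite{DLR}, by \eqref{eq:swap}. Their theorem is therefore the special case $q=2+2\lambda_d$, $\alpha=\lambda_d$, under stronger hypotheses.

Without $U$, the kernel comes from a Riccati equation. For a field $K_t(x,v)$ with partial gradients $D_1K$ and $D_2K$, set
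\begin{align}
G_t(x,v)&=\delta\hb(x,\mu_t,Du_t(x),v)+D_y\hb(x,\mu_t,Du_t(x))\,D_1K_t(x,v),\label{eq:G}\\
\mathcal N_t(K)(x,v)&=\beta_t(x)\cdot D_1K_t(x,v)+\beta_t(v)\cdot D_2K_t(x,v)+\delta H(x,\mu_t,Du_t(x),v)\notag\\
&\qquad+\int D_2K_t(x,z)\cdot G_t(z,v)\,\mu_t(dz).\notag
\end{align}
The Riccati equation is
\begin{equation}\label{eq:Ric}
K_s=P_{s,T}K_T+\int_s^TP_{s,t}\mathcal N_t(K)\,dt,\qquad K_T(x,v)=\delta g(x,\mu_T,v).
\end{equation}
A solution on $[s,T]$ is required to be bounded in $W^{2,\infty}(\R^{2d})$. We call the equilibrium \emph{linearly stable} if there is a solution on $[0,T]$.

\begin{theorem}\label{th:main}
Let Assumptions N and D hold, and let $(\mu,u)$ be an equilibrium satisfying Assumption S. Then $(\mu,u)$ is linearly stable, and the CLT holds with the kernel \eqref{eq:G}.
\end{theorem}

\subsection{Criteria for stability, and examples}
A \emph{Lipschitz master field} is a Borel function $U(t,x,m)$ on $[0,T]\times\R^d\times\cP$ with two properties. It is bounded in $W^{2,\infty}$ as a function of $x$, and uniformly $\dd$-Lipschitz in $m$. And from each $(s,m)$ there is an equilibrium with $u_t=U(t,\cdot,\mu_t)$. No derivative in $t$ or $m$ is required.

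\begin{theorem}\label{th:criteria}
Let Assumptions N and D hold.
\begin{enumerate}[(a)]
\item If there is a Lipschitz master field, then the corresponding equilibrium from $(0,\mu_0)$ satisfies Assumption S.
\item Suppose that $H=H_0(x,y)+F(x,m)$, where $|D_xH_0|\le C(1+|y|)$ and $D^2_yH_0\le-c_RI$ on $\{|y|\le R\}$ for some constants $c_R>0$. Suppose that $F$ and $g$ are monotone, that is, $\la m-m',F(\cdot,m)-F(\cdot,m')\ra\ge0$ and likewise for $g$. Then there is a Lipschitz master field, and so the CLT holds.
\item Given an equilibrium, let
\[
\Pi(r,\rho)=\limsup_{n\to\infty}\ \sup\big\{\PP_{s,w,\bx}(\dd_t>r):\ s\le t,\ \dd(m^n_{\bx},\mu_s(w))\le\rho\big\}.
\]
Assumption S holds if and only if the equilibrium is linearly stable and, for each $r>0$, $\Pi(r,\rho)=O(\rho^2)$ as $\rho\to0$.
\end{enumerate}
\end{theorem}

Part (b) allows $g(x,m)=\Gamma(\la m,k\ra)k(x)$, with $k\in C_b^\infty$ and $\Gamma$ nondecreasing and only $C^1$. Assumption M then fails in general, already at time $T$. By (c), linear stability gives the CLT as soon as the escape probabilities vanish for small $\rho$.

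\begin{theorem}\label{th:examples}
There are games with $d=1$, no common noise and smooth data satisfying Assumptions N and D, of each of the following kinds.
\begin{enumerate}[(a)]
\item The MFG has exactly one equilibrium from every $(s,m)$, and $\dd_t\to0$ in probability for each $t$. Yet $|\la S^n_T,\sin\ra|\to\infty$ in probability.
\item Assumption S, and hence the CLT, holds for an equilibrium from $(0,\mu_0)$. Yet the MFG has a continuum of equilibria from another initial law.
\end{enumerate}
\end{theorem}

\section{Main estimates}\label{se:estimates}

In this section Assumptions N and D hold, and $(\mu,u)$ is an equilibrium. The game is started from $(s,w,\bx)$, and expectations refer to this starting point. Constants and moduli do not depend on $n$, $i$, $s$, $w$ or $\bx$.

The function $H$ is concave in $y$, and $\hb$ is a Lipschitz supergradient. Hence $\hb=D_yH$ and
\begin{equation}\label{eq:Taylor}
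|H(x,m,y')-H(x,m,y)-\hb(x,m,y)\cdot(y'-y)|\le C|y'-y|^2 .
\end{equation}
Writing $H(x,m,y)=H(x,m,0)+y\cdot\int_0^1\hb(x,m,\lambda y)d\lambda$ turns \eqref{eq:Nash} into a linear equation with a drift of linear growth. The Feynman--Kac formula then gives $|v^{n,i}|\le\sup|g|+T\sup|H(\cdot,\cdot,0)|$. Also, $\hb$, $H$ and $g$ are Lipschitz in $(x,m)$ for bounded $y$, so $\beta$ is bounded and Lipschitz in $x$.

\subsection{Preliminary estimates}

\begin{lemma}\label{le:Ito}
Let $\Phi_s=P_{s,T}\Phi_T+\int_s^TP_{s,t}\Psi_tdt$ on $(\R^d)^k$, with $\Psi$ bounded and $\Phi_T$ bounded in $W^{1,\infty}$. Let $dX^l_t=c^l_tdt+\sigma dB^l_t+\sigma_0dW_t$ for $l\le k$, with $\int|c^l_t|^2dt<\infty$ almost surely. Then, along $(X^1,\dots,X^k)$,
\[
d\Phi_t=\Big(-\Psi_t+\sum_lD_l\Phi_t\cdot c^l_t\Big)dt+\sum_lD_l\Phi_t\cdot\sigma dB^l_t+(\text{a stochastic integral against }W).
\]
\end{lemma}

\begin{proof}
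Suppose first that $c=0$. By the Markov property, $\Phi_t+\int\Psi\,dt$ is a martingale. Conditionally on $W$, It\^o's formula for the heat semigroup represents $\Psi_r(X_r)$ as a stochastic integral against the $B^l$. Projecting on $\cF_t$ shows that the $B^l$-integrand of $\E[\Psi_r(X_r)|\cF_t]$ is $\sigma^\top D_lP_{t,r}\Psi_r(X_t)$. The same holds for $\Phi_T$, and the stochastic Fubini theorem, justified by \eqref{eq:smooth}, gives the claim. In general, the law of $(W,X)$ is absolutely continuous with respect to its law for $c=0$. So the formula persists with $d(X^l-\sigma_0W)$ in place of $\sigma dB^l$.
\end{proof}

\begin{lemma}\label{le:BSDE}
Let $|\Delta|\le M$ and $d\Delta_t=\Xi_tdt+\zeta_t\cdot\sigma dB^i_t+dN_t$ on $[t_0,t_1]$, where $N$ is a continuous local martingale orthogonal to $B^i$ and $|\Xi|\le M|\zeta|^2+R$. For each $\eps>0$ there are $\lambda$ and $C$, depending only on $M$, $\sigma$ and $\eps$, such that for all stopping times $\tau\in[t_0,t_1]$,
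\[
e^{\lambda\tau}\Delta_\tau^2+\E\Big[\int_\tau^{t_1}e^{\lambda t}|\zeta_t|^2dt\,\Big|\,\cF_\tau\Big]\le\E\Big[Ce^{\lambda t_1}\Delta_{t_1}^2+\eps\int_\tau^{t_1}e^{\lambda t}R_t^2dt\,\Big|\,\cF_\tau\Big].
\]
\end{lemma}

\begin{proof}
Let $\phi(y)=\cosh(\eta y)-1$. For large $\eta$ we have $\frac12\phi''|\sigma^\top\zeta|^2-M|\phi'||\zeta|^2\ge|\zeta|^2$. On $[-M,M]$ we have $y^2\le\phi(y)\le Cy^2$ and, for large $\lambda$, $|\phi'|R\le\eps R^2+\lambda\phi$. Apply It\^o's formula to $e^{\lambda t}\phi(\Delta_t)$, discard the bracket of $N$, and localize.
\end{proof}

Put $z^i_t=Du_t(X^i_t)$ and $\Delta^i_t=v^{n,i}(t,\bX_t)-u_t(X^i_t)$. By \eqref{eq:Y} and Lemma \ref{le:Ito}, the drift of $\Delta^i$ is
\[
(Z^i-z^i)\cdot b^i-H(X^i,m^n,Z^i)+H(X^i,\mu,z^i).
\]
By \eqref{eq:Taylor}, its size is at most $C|Z^i-z^i|^2+C\dd_t$. Lemma \ref{le:BSDE} gives
\begin{equation}\label{eq:zero}
|\Delta^i_\tau|^2+\E\Big[\int_\tau^{t_1}|Z^i_t-z^i_t|^2dt\,\Big|\,\cF_\tau\Big]\le C\,\E\Big[|\Delta^i_{t_1}|^2+\int_\tau^{t_1}\dd_t^2dt\,\Big|\,\cF_\tau\Big].
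\end{equation}

To measure sampling errors, let $R_n=n^{1/(2d+2)}$ and
\[
\gamma_n(m)=\frac1{R_n}+\iint\Big(\frac{|x-x'|}{R_n}\wedge1\Big)m(dx)m(dx').
\]
This function is $2$-Lipschitz for $\dd$ and invariant under translations. As $\beta$ is bounded, $\gamma_n(\mu_t)\le C\gamma_n(\mu_s)$ for $s\le t$. In particular, for an equilibrium from $(0,\mu_0)$,
\begin{equation}\label{eq:kappa}
\gamma_n(\mu_t(w))\le Cn^{-\kappa},\qquad\kappa=\frac{p'\wedge1}{2d+2}.
\end{equation}

\begin{lemma}\label{le:emp}
If $\xi_1,\dots,\xi_n$ are independent and the average of their laws is $\nu$, then $\|\dd(m^n_{\bm\xi},\nu)\|_p\le C_p\gamma_n(\nu)$ for all $p<\infty$.
\end{lemma}

\begin{proof}
Some ball of radius $R_n$ has $\nu$-measure at least $1-\gamma_n(\nu)$. Partition it into $CR_n^{2d}$ cells $Q$ of diameter at most $1/R_n$. Then
\[
\E\,\dd(m^n_{\bm\xi},\nu)\le C\gamma_n(\nu)+\sum_Q\sqrt{\nu(Q)/n}\le C\gamma_n(\nu)+CR_n^dn^{-1/2},
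\]
and $R_n^dn^{-1/2}=1/R_n$. Higher moments follow from McDiarmid's inequality.
\end{proof}

Let $\hX^i$ have drift $\beta_t(\hX^i_t)$, and the same initial state and noises as $X^i$. Let $\hm^n_t$ be the empirical measure of the $\hX^i_t$. Put
\[
\theta^i_t=b^i_t-\beta_t(X^i_t),\qquad \varrho_s=\dd(m^n_{\bx},\mu_s(w))+\gamma_n(\mu_s(w)).
\]
Given $W$, the $\hX^i_t$ are independent. Since $\beta$ is Lipschitz, their average law is within $C\dd(m^n_{\bx},\mu_s)$ of $\mu_t$. Lemma \ref{le:emp} therefore gives
\begin{equation}\label{eq:hat}
\|\dd(\hm^n_t,\mu_t)\|_p\le C_p\varrho_s .
\end{equation}

\begin{lemma}\label{le:forward}
For $p\ge2$ and $L<\infty$ there are $h>0$ and $C$ with the following property. Let $s=t_0<\dots<t_k\le T$ have mesh at most $h$, with $k\le1+T/h$. Suppose that $\max_i|\Delta^i_{t_l}|\le L\dd_{t_l}+e_l$ for $1\le l\le k$, where the $e_l$ are random variables. Then
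\[
\max_i|\Delta^i_s|+\sup_{s\le t\le t_k}\|\dd_t\|_p\le C\big(\varrho_s+\max_l\|e_l\|_p\big).
\]
The constants depend on $g$, $u$ and $T$ only through upper bounds for $|g|$, $\|u_t\|_{2,\infty}$ and $T$.
\end{lemma}

\begin{proof}
Let $\mathsf c_t=\frac1n\sum_i\sup_{r\le t}|X^i_r-\hX^i_r|$. By \eqref{eq:zero} and the boundedness of $\Delta^i$, all its moments are finite. We have $\dd_t\le\mathsf c_t+\dd(\hm^n_t,\mu_t)$, and
\[
|b^i_t-\beta_t(\hX^i_t)|\le C\big(|Z^i_t-z^i_t|+\dd_t+|X^i_t-\hX^i_t|\big).
\]
Recall Garsia's lemma \cite[Chapter VI]{DM}: if $A$ is continuous, adapted and increasing from $0$, and $\E[A_\infty-A_\tau|\cF_\tau]\le\E[\xi|\cF_\tau]$ for all stopping times, then $\|A_\infty\|_r\le r\|\xi\|_r$ for $r\ge1$. With \eqref{eq:zero} and \eqref{eq:hat}, it gives
\[
\Big\|\Big(\int_{t_{l-1}}^{t_l}|Z^i_t-z^i_t|^2dt\Big)^{1/2}\Big\|_p\le C(1+L)\big(\|\mathsf c_{t_l}\|_p+\varrho_s\big)+C\|e_l\|_p .
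\]
Hence, for $h\le1$,
\[
\|\mathsf c_{t_l}\|_p\le\|\mathsf c_{t_{l-1}}\|_p+C(1+L)\sqrt h\,\big(\|\mathsf c_{t_l}\|_p+\varrho_s+\|e_l\|_p\big).
\]
Choose $h$ with $C(1+L)\sqrt h\le1/2$ and iterate from $\mathsf c_s=0$. This bounds $\|\dd_t\|_p$. Then \eqref{eq:zero} on $[t_0,t_1]$ bounds $\Delta^i_s$.
\end{proof}

From now on the equilibrium starts from $(0,\mu_0)$.

\begin{corollary}\label{co:equiv}
Assumption S holds if and only if, for some $L$ and $\eps_n\to0$ and all $n,i,s,w,\bx$,
\begin{equation}\label{eq:calm}
|v^{n,i}(s,\bx)-u_s(w,x_i)|\le L\,\dd(m^n_{\bx},\mu_s(w))+\eps_n .
\end{equation}
Moreover, \eqref{eq:calm} implies, with $C_p$ independent of the sequence $(\eps_n)$,
\begin{equation}\label{eq:Lp}
\sup_{t\ge s}\|\dd_t\|_p\le C_p\big(\dd(m^n_{\bx},\mu_s(w))+\eps_n+n^{-\kappa}\big),\qquad p<\infty .
\end{equation}
\end{corollary}

\begin{proof}
Since $|\Delta^i_T|\le C\dd_T$, Assumption S and \eqref{eq:zero} give \eqref{eq:calm}. Lemma \ref{le:forward} and \eqref{eq:kappa} give \eqref{eq:Lp}, which implies Assumption S.
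\end{proof}

\subsection{The Riccati equation}

\begin{lemma}\label{le:Ric}
Either \eqref{eq:Ric} has a unique solution on $[0,T]$, or there is $t_*\in[0,T)$ such that it has a unique solution on every $[s,T]$ with $s>t_*$, and $D_2K$ is unbounded on $(t_*,T]$. On any interval $[s,T]$ of existence, $D^2K_t$ is uniformly continuous in $(x,v)$, uniformly in $(t,w)$, and $\la\mu_t,K_t(x,\cdot)\ra=0$. In particular, $G$ is a bounded kernel.
\end{lemma}

\begin{proof}
The map $\mathcal N_t$ is Lipschitz from bounded sets of $W^{2,\infty}$ to $W^{1,\infty}$, and
\begin{align*}
\|\mathcal N_t(K)\|_{0,\infty}&\le C(1+\|D_2K_t\|_{0,\infty})(1+\|K_t\|_{1,\infty}),\\
\|\mathcal N_t(K)\|_{1,\infty}&\le C(1+\|K_t\|_{1,\infty})(1+\|K_t\|_{2,\infty}).
\end{align*}
By \eqref{eq:smooth} and the contraction principle, there is a unique local solution, whose lifespan depends only on the $W^{2,\infty}$ bound of the terminal value. If $D_2K$ stays bounded, the singular Gronwall inequality bounds $K$ first in $W^{1,\infty}$ and then in $W^{2,\infty}$. This proves the alternative.

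The function $D^2P_{s,T}K_T$ inherits the modulus of continuity of $D^2K_T$. The $\frac12$-H\"older norm of $D^2P_{s,t}\mathcal N_t(K)$ is at most $C(t-s)^{-3/4}$, which is integrable. This proves uniform continuity.

Finally, let $\overline K_t(x)=\la\mu_t,K_t(x,\cdot)\ra$. Apply Lemma \ref{le:Ito} to $K$, where $X^1$ starts from $x$ and has no drift, while $X^2$ starts with law $\mu_s$ and has drift $\beta$. Take expectations. Since $\delta g$, $\delta H$ and $\delta\hb$ are centered,
\[
\overline K_s=\int_s^TP_{s,t}\Big[\beta_t\cdot D\overline K_t+\int D_2K_t(\cdot,z)\cdot D_y\hb(z,\mu_t,Du_t(z))D\overline K_t(z)\,\mu_t(dz)\Big]dt .
\]
By \eqref{eq:smooth} and Gronwall's inequality, $\overline K=0$.
\end{proof}

Until the end of the next subsection we work on an interval on which $K$ is a solution, and constants may depend on its bounds there. Define
\[
k_t(x,m)=\la m,K_t(x,\cdot)\ra,\qquad \pi_t(x,m)=\la m,D_1K_t(x,\cdot)\ra,\qquad a_t(x,m)=\la m,G_t(x,\cdot)\ra .
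\]
The integrands are bounded, Lipschitz and centered, so each of the three is $O(\dd(m,\mu_t))$. With $z=Du_t(x)$ and $\pi=\pi_t(x,m)$, define the remainders
\begin{align*}
r^1_t(x,m)&=\hb(x,m,z+\pi)-\beta_t(x)-a_t(x,m),\\
r^2_t(x,m)&=H(x,m,z+\pi)-H(x,\mu_t,z)-\beta_t(x)\cdot\pi-\la m,\delta H(x,\mu_t,z,\cdot)\ra,\\
r^3_t(x,m)&=\int D_2K_t(x,v)\cdot a_t(v,m)\,(m-\mu_t)(dv),\\
r^4_T(x,m)&=g(x,m)-g(x,\mu_T)-k_T(x,m).
\end{align*}

\begin{lemma}\label{le:rem}
There is a modulus $\omega$ such that each $r(m)=r^l_t(x,m)$ has the following properties, uniformly in $(t,w,x)$. In (d), take $t=T$ for $l=4$, as elsewhere.
\begin{enumerate}[(a)]
\item $|r(m)|\le\omega(\dd(m,\mu_t))\,\dd(m,\mu_t)$.
\item $|r(m)-r(m')|\le\omega(\eta)\|m-m'\|_{\rm TV}$ if $m$ and $m'$ are within $\dd$-distance $\eta$ of $\mu_t$.
\item $\E\,r(m^n_{\bm\xi})=o(n^{-1/2})$ for an i.i.d.\ sample $\bm\xi$ from $\mu_t$.
\item For each $\lambda>0$ there is $\eta>0$ such that, for large $n$ and all $i$,
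\[
\E\exp\Big(\lambda n\,|r^l_t(\xi_i,m^n_{\bm\xi})|^2\,\mathbf 1_{\{\dd(m^n_{\bm\xi},\mu_t)\le\eta\}}\Big)\le3 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $l\in\{1,2,4\}$. Then $r(\mu_t)=0$. By the chain rule, \eqref{eq:G} and $D_yH=\hb$, the flat derivative of $r$ vanishes at $\mu_t$. By Assumption D, its $W^{1,\infty}$ norm at $m$ is at most $\omega(\dd(m,\mu_t))$. As $\dd$-balls are convex, (a) and (b) follow. For (c), write
\[
r^1(m)=\big[\hb(x,m,z)-\hb(x,\mu_t,z)-\la m,\delta\hb(x,\mu_t,z,\cdot)\ra\big]+O\big(\omega(\dd(m,\mu_t))\,|\pi|\big).
\]
At $m=m^n_{\bm\xi}$, the bracket has mean $o(n^{-1/2})$ by \eqref{eq:bias}. So has the last term, because $\|\pi\|_2\le Cn^{-1/2}$, and $\|\omega(\dd)\|_2\to0$ by Lemma \ref{le:emp} and \eqref{eq:kappa}. The cases $l=2,4$ are the same.

Let $l=3$. The functions $G_t(v,\cdot)$ are centered, and depend uniformly continuously on $v$ in the $W^{1,\infty}$ norm. Hence the functions $v\mapsto D_2K_t(x,v)\cdot a_t(v,m)/\dd(m,\mu_t)$ are uniformly bounded and uniformly equicontinuous. This gives (a). Up to a constant, the flat derivative of $r^3$ at $(m,v')$ is
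\[
D_2K_t(x,v')\cdot a_t(v',m)+\int D_2K_t(x,v)\cdot G_t(v,v')\,(m-\mu_t)(dv).
\]
It is $O(\dd(m,\mu_t))$, which gives (b). Only diagonal terms contribute to $\E\,r^3(m^n_{\bm\xi})$, which is therefore $O(1/n)$.

We turn to (d). Condition on $\xi_i=x$, and replace $\xi_i$ in the empirical measure by an independent copy. This changes $r$ and $\dd$ by $O(1/n)$. Let $\chi$ be $1$-Lipschitz, equal to $1$ on $[0,2]$ and to $0$ on $[3,\infty)$, and put $\widetilde r(m)=r(m)\chi(\dd(m,\mu_t)/\eta)$. It suffices to bound the exponential moment of $\widetilde r$ for the new sample, with $x$ fixed.

By (a) and (b), $\widetilde r$ is $C\omega(3\eta)$-Lipschitz for the total variation distance on all of $\cP$. McDiarmid's inequality shows that $\sqrt n(\widetilde r-\E\widetilde r)$ is subgaussian with parameter $C\omega(3\eta)$. By (c), Lemma \ref{le:emp} and \eqref{eq:kappa},
\[
|\E\widetilde r|\le o(n^{-1/2})+C\,\PP\big(\dd(m^n_{\bm\xi},\mu_t)>2\eta\big)=o(n^{-1/2}).
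\]
Choosing $\eta$ small gives (d).
\end{proof}

\subsection{Main estimate}
Put $a^i_t=a_t(X^i_t,m^n_t)$ and
\[
\mathcal R_i=\sum_{l=1}^3\E\int_s^T|r^l_t(X^i_t,m^n_t)|^2dt+\E|r^4_T(X^i_T,m^n_T)|^2 .
\]

\begin{proposition}\label{pr:main}
If $K$ solves \eqref{eq:Ric} on $[s,T]$, then
\begin{align}
\frac1n\sum_i\E\int_s^T|\theta^i_t-a^i_t|^2dt&\le\frac Cn\sum_i\mathcal R_i+\frac C{n^2},\label{eq:main1}\\
\max_i|v^{n,i}(s,\bx)-u_s(x_i)-k_s(x_i,m^n_{\bx})|^2&\le C\max_i\mathcal R_i+\frac C{n^2}.\label{eq:main2}
\end{align}
\end{proposition}

\begin{proof}
A superscript $ij$ denotes evaluation at $(X^i_t,X^j_t)$, and $r^{l,i}=r^l_t(X^i_t,m^n_t)$. Define
\[
\widetilde\Delta^i=\Delta^i-\frac1n\sum_{j\ne i}K^{ij},\qquad \pi^i=\frac1n\sum_{j\ne i}D_1K^{ij},\qquad \zeta^i=Z^i-z^i-\pi^i .
\]
The process $\widetilde\Delta^i$ is bounded, its $B^i$-martingale part is $\int\zeta^i\cdot\sigma dB^i$, and $\widetilde\Delta^i_T=r^{4,i}+O(1/n)$. Since $\hb$ is Lipschitz in $y$,
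\begin{equation}\label{eq:theta}
|\theta^i-a^i|\le C|\zeta^i|+|r^{1,i}|+C/n .
\end{equation}
By Lemma \ref{le:Ito}, the drift of $K^{ij}$ is
\[
D_1K^{ij}\cdot\theta^i+D_2K^{ij}\cdot\theta^j-\delta H(X^i,\mu,z^i,X^j)-\int D_2K(X^i,v)\cdot G(v,X^j)\,\mu(dv).
\]
Now use the identity $(Z^i-z^i)\cdot b^i-\pi^i\cdot\theta^i=\zeta^i\cdot b^i+\pi^i\cdot\beta(X^i)$, and add and subtract $\frac1n\sum_jD_2K^{ij}\cdot a^j$. The drift of $\widetilde\Delta^i$ is found to be
\begin{multline*}
\big[\zeta^i\cdot b^i-H(X^i,m^n,Z^i)+H(X^i,m^n,z^i+\pi^i)\big]\\
-r^{2,i}-r^{3,i}-\frac1n\sum_{j\ne i}D_2K^{ij}\cdot(\theta^j-a^j)+O(1/n).
\end{multline*}
The bracket is $O(|\zeta^i|^2)$ by \eqref{eq:Taylor}. By \eqref{eq:theta}, Lemma \ref{le:BSDE} applies with
\[
R^i=|r^{2,i}|+|r^{3,i}|+\frac Cn\sum_j\big(|\zeta^j|+|r^{1,j}|\big)+\frac Cn .
\]
The quantities $\E\int|\zeta^j|^2dt$ are finite by \eqref{eq:zero}. Average the conclusion of the lemma over $i$, with $\tau=s$, and choose $\eps$ small enough to absorb them. This bounds $\frac1n\sum_i\E\int|\zeta^i|^2dt$ by the right-hand side of \eqref{eq:main1}, and \eqref{eq:theta} gives \eqref{eq:main1}. Inserting this bound into the inequality for a single $i$ gives \eqref{eq:main2}.
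\end{proof}

\subsection{Self-improvement of the law of large numbers}

\begin{proposition}\label{pr:improve}
Under Assumption S the equilibrium is linearly stable, and \eqref{eq:calm} holds with a larger $L$ and with $\eps_n=n^{-\kappa}$ for large $n$.
\end{proposition}

\begin{proof}
\textbf{Step 1: an expansion.} Let \eqref{eq:calm} hold, and let $K$ be a solution on $[s,T]$. Put $\varrho=\dd(m^n_{\bx},\mu_s)+\eps_n+n^{-\kappa}$. By \eqref{eq:Lp} we have $\|\dd_t\|_4\le C\varrho$, and Markov's inequality gives $\|\omega(\dd_t)\|_4\le\omega(\sqrt\varrho)+C\sqrt\varrho$. Also $1/n\le\varrho^2$. Lemma \ref{le:rem}(a) and \eqref{eq:main2} therefore yield
\begin{equation}\label{eq:exp}
|v^{n,i}(s,\bx)-u_s(x_i)-k_s(x_i,m^n_{\bx})|\le\widetilde\omega(\varrho)\,\varrho .
\end{equation}
The modulus $\widetilde\omega$ depends on $L$ and on the bounds for $K$, but not on the sequence $(\eps_n)$.

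\textbf{Step 2: no blow-up.} Fix $w$, $x$, $m$ and $\eta\in(0,1)$. Choose configurations with $x_1=x$ and $m^n_{\bx}\to\mu_s+\eta(m-\mu_s)$. Compare \eqref{eq:calm} with \eqref{eq:exp}, let $n\to\infty$, divide by $\eta$, and let $\eta\to0$. As $k_s$ is linear in $m$ and vanishes at $\mu_s$, we get
\begin{equation}\label{eq:kLip}
|k_s(x,m)|\le L\,\dd(m,\mu_s).
\end{equation}
Take for $m$ the image of $\mu_s$ under $v\mapsto v+\eta\phi(v)$, with $\phi$ bounded, and let $\eta\to0$. This gives $|\la\mu_s,D_2K_s(x,\cdot)\cdot\phi\ra|\le L\la\mu_s,|\phi|\ra$. For $s>0$ the measure $\mu_s$ has full support, by Girsanov's theorem. Thus $|D_2K_s|\le L$, a bound that does not depend on $s$. By Lemma \ref{le:Ric}, $K$ exists on $[0,T]$, and then \eqref{eq:exp} and \eqref{eq:kLip} hold uniformly in $s\in[0,T]$.

\textbf{Step 3: the rate.} Let $\overline\eps_n\le\eps_n$ be the least nonnegative constant for which \eqref{eq:calm} holds with $L+1$ in place of $L$. Apply Step 1 to the pair $(L+1,\overline\eps_n)$, and fix $\varrho_*>0$ with $\widetilde\omega(\varrho_*)\le1/2$. Write $\dd_s=\dd(m^n_{\bx},\mu_s)$ and $\varrho=\dd_s+\overline\eps_n+n^{-\kappa}$. If $\varrho\le\varrho_*$, then \eqref{eq:exp} and \eqref{eq:kLip} give
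\[
|v^{n,i}(s,\bx)-u_s(x_i)|\le(L+\tfrac12)\dd_s+\tfrac12(\overline\eps_n+n^{-\kappa}).
\]
If $\varrho>\varrho_*$ and $n$ is large, then $\dd_s\ge\varrho_*/2\ge\eps_n$, and \eqref{eq:calm} bounds the same quantity by $(L+1)\dd_s$. By minimality, $\overline\eps_n\le\frac12(\overline\eps_n+n^{-\kappa})$.
\end{proof}

\section{Proofs of the central limit theorems}\label{se:CLT}

The game now starts at time $0$ from i.i.d.\ states. We use the notation $\hX^i$, $\hm^n_t$, $\theta^i$ and $a^i_t=\la m^n_t,G_t(X^i_t,\cdot)\ra$ in the settings of both theorems. Given $W$, the paths $\hX^i$ are i.i.d.\ with law $\mu$. By Girsanov's theorem, the relative entropy of the law of $(W,\bX)$ with respect to that of $(W,\widehat{\bX})$, up to time $t$, is at most
\[
\mathcal E_t=\frac12\sum_i\E\int_0^t|\sigma^{-1}\theta^i_r|^2dr .
\]
So, for any functional $\Psi\ge0$ of the paths up to time $t$,
\begin{equation}\label{eq:DV}
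\E\,\Psi(W,\bX)\le\mathcal E_t+\log\E\,e^{\Psi(W,\widehat{\bX})}.
\end{equation}

\subsection{From a linearized drift to the CLT}

\begin{lemma}\label{le:volterra}
For any kernel and almost every $w$, the operator $\cV$ has spectral radius zero.
\end{lemma}

\begin{proof}
All norms are in $L^2(\mu)$. For $\psi$ as in \eqref{eq:rep}, let $J_t(\psi)^2=\|\psi-\E[\psi|\cF_t]\|^2=\int_t^T\|\sigma^\top h_r\|^2dr$. The integrand of $\cV\psi$ at time $r$ is $\cF_r$-measurable, and its norm is at most $c\|\sigma^\top h_r\|$. Hence $J_t(\cV\psi)\le c\int_t^T\|\sigma^\top h_r\|dr$, and $\|\cV\psi\|$ obeys the same bound with $t=0$.

Consider the equivalent norm $\|\psi\|_\lambda=\|\psi\|+\sup_te^{\lambda t}J_t(\psi)$. Integration by parts gives $\int_t^Te^{\lambda r}\|\sigma^\top h_r\|^2dr\le2e^{-\lambda t}\|\psi\|_\lambda^2$. By the Cauchy--Schwarz inequality, $\|\cV\psi\|_\lambda\le2c\sqrt{2/\lambda}\,\|\psi\|_\lambda$. Let $\lambda\to\infty$.
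\end{proof}

\begin{proposition}\label{pr:transfer}
In the setting of Theorem \ref{th:classical} or \ref{th:main}, let $G$ be a kernel. Suppose that
\begin{equation}\label{eq:crit}
\limsup_n\mathcal E_T<\infty\qquad\text{and}\qquad\sum_i\int_0^T|\theta^i_t-a^i_t|^2dt\to0\ \text{ in probability}.
\end{equation}
Then the CLT holds with kernel $G$.
\end{proposition}

\begin{proof}
\textbf{Step 1: contiguity.} Apply \eqref{eq:DV} to a multiple of the indicator of a set $E$. For large $n$,
\begin{equation}\label{eq:contig}
\PP\big((W,\bX)\in E\big)\le\frac{C}{\log\big(1+1/\PP((W,\widehat{\bX})\in E)\big)} .
\end{equation}
Thus convergence in probability, and tightness in any Polish space, pass from functionals of $(W,\widehat{\bX})$ to the same functionals of $(W,\bX)$.

\textbf{Step 2: the limit law.} Let $\psi=(I-\cV)^{-1}(\phi-\la\mu,\phi\ra)$, with representation \eqref{eq:rep}, and write $h^i=h(X^i)$. These objects depend on the whole path $W$. We therefore add $\sigma(W)$ to the initial $\sigma$-field; the $B^i$ remain Brownian motions, and the representation theorem in this filtration provides jointly measurable versions. By absolute continuity,
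\[
\la S^n,\psi\ra=\frac1{\sqrt n}\sum_i\psi_0(X^i_0)+\frac1{\sqrt n}\sum_i\int_0^Th^i_t\cdot\sigma dB^i_t+\frac1{\sqrt n}\sum_i\int_0^Th^i_t\cdot\theta^i_t\,dt .
\]
By the conditional LLN for $\widehat{\bX}$ and Step 1, $\frac1n\sum_i\int_0^T|\sigma^\top h^i_t|^2dt$ converges in probability to $\|\psi\|^2-\|\psi_0\|^2$. By \eqref{eq:crit} and the Cauchy--Schwarz inequality, we may replace $\theta^i$ by $a^i$ in the last sum. Next,
\[
\frac1{\sqrt n}\sum_i\int_0^Th^i_t\cdot a^i_t\,dt-\la S^n,\cV\psi\ra=\frac1{n^{3/2}}\sum_{i,j}\chi(X^i,X^j),
\]
where $\chi(x,v)=\int_0^Th_t(x)\cdot G_t(x_t,v_t)dt-\cV\psi(v)$. The function $\chi$ belongs to $L^2(\mu\otimes\mu)$, is centered in each variable, and is integrable on the diagonal. So the right-hand side tends to zero in probability for $\widehat{\bX}$, and hence for $\bX$. Therefore
\[
\la S^n,\phi\ra=\la S^n,\psi-\cV\psi\ra=\frac1{\sqrt n}\sum_i\psi_0(X^i_0)+\frac1{\sqrt n}\sum_i\int_0^Th^i_t\cdot\sigma dB^i_t+o_{\PP}(1).
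\]
Apply the martingale CLT to the second sum, conditionally on $(W,\bX_0)$, and the classical CLT to the first, conditionally on $W$. This gives Definition \ref{def:CLT}(i).

\textbf{Step 3: tightness.} By Steps 1 and 2, it remains to prove tightness for $\widehat{\bX}$. Fix a $\frac13$-H\"older path $w$. Choose $\gamma\in(0,1)$ with $\gamma<q-d/2$ and $2(\alpha+\gamma)\le p'$. The Fourier transform gives
\[
\|\delta_x-\delta_{x'}\|_{\cH^{-q,\alpha}}\le C(1+|x|+|x'|)^\alpha|x-x'|^\gamma .
\]
The $\frac13$-H\"older norm of $\hX^i$ is at most $C_w(1+|X^i_0|+\|B^i\|_{C^{1/3}})$. Hence the $\frac\gamma3$-H\"older norm $\Lambda_i$ of the $\cH^{-q,\alpha}$-valued path $t\mapsto\delta_{\hX^i_t}$ is square integrable.

Let $e_i$ be independent random signs. Given the paths, the Kahane--Khintchine inequality and Kolmogorov's criterion bound the expected $\frac\gamma6$-H\"older norm of $n^{-1/2}\sum_ie_i\delta_{\hX^i_t}$ by $C(\frac1n\sum_i\Lambda_i^2)^{1/2}$. By symmetrization, the expected $\frac\gamma6$-H\"older norm of $\sqrt n(\hm^n_t-\mu_t)$ is bounded in $n$. Its finite-dimensional laws converge, by the CLT in Hilbert space. So it converges in law for almost every $w$. By dominated convergence it also converges in law unconditionally, and in particular it is tight.
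\end{proof}

\subsection{Proof of Theorem \ref{th:main}}
By Proposition \ref{pr:improve}, $K$ exists on $[0,T]$. Apply \eqref{eq:Lp} conditionally on $\bX_0$, with the improved $\eps_n$, and use Lemma \ref{le:emp}. This gives $\sup_t\|\dd_t\|_p\le C_pn^{-\kappa}$ for every $p$. Hence
\[
\sup_t\PP(\dd_t>\eta)=o(1/n)\qquad\text{for every }\eta>0 .
\]
Fix $\lambda>0$, and take $\eta$ from Lemma \ref{le:rem}(d). The remainders are bounded, so \eqref{eq:DV} gives
\[
n\,\E|r^l_t(X^i_t,m^n_t)|^2\le\frac{\mathcal E_T+\log3}\lambda+Cn\,\PP(\dd_t>\eta).
\]
Integrating \eqref{eq:main1} over the initial configuration, we obtain
\begin{equation}\label{eq:An}
A_n:=\sum_i\E\int_0^T|\theta^i_t-a^i_t|^2dt\le\frac{C(1+\mathcal E_T)}\lambda+o(1),
\end{equation}
where $C$ does not depend on $\lambda$.

Since $G$ is bounded and centered, Hoeffding's inequality gives $\E\exp(cn|a_t(\hX^i_t,\hm^n_t)|^2)\le C$ for some $c>0$. By \eqref{eq:DV}, $\sum_i\E|a^i_t|^2\le C(1+\mathcal E_t)$. Consequently
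\[
\mathcal E_t\le C\int_0^t(1+\mathcal E_r)dr+CA_n .
\]
By \eqref{eq:zero}, $\mathcal E_T$ is finite, so Gronwall's inequality gives $\mathcal E_T\le C(1+A_n)$. Taking $\lambda$ large in \eqref{eq:An} shows that $\limsup_n\mathcal E_T<\infty$. Letting $\lambda\to\infty$ then shows that $A_n\to0$. Proposition \ref{pr:transfer} completes the proof. \qed

\subsection{Proof of Theorem \ref{th:classical}}
For a function $F$ on $\cP^1$ and an i.i.d.\ sample $\bm\xi$ from $m$, put
\[
\rho_n(F)=F(m^n_{\bm\xi})-F(m)-\la m^n_{\bm\xi},\delta F(m,\cdot)\ra .
\]

\begin{lemma}\label{le:linear}
Under the hypotheses of Theorem \ref{th:classical}, let $M=1+\int|v|^2m(dv)<\infty$. For each $(t,x)$, the quantity $n\E|\rho_n(\tb(t,x,\cdot))|^2$ is at most $CM$ and tends to $0$.
\end{lemma}

\begin{proof}
Suppose that $\delta F$ is continuous, and uniformly Lipschitz in $v$. In the notation of \eqref{eq:swap}, the Efron--Stein inequality gives
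\[
n\Var\rho_n(F)\le\frac12\,\E\Big|\int_0^1\Big[\Theta\big(\lambda m^n_{\bm\xi}+(1-\lambda)m^n_{\bm\xi'}\big)-\Theta(m)\Big]d\lambda\Big|^2 .
\]
This is at most $CM$, and it tends to $0$ by dominated convergence. It applies to $F=\hb(x,\cdot,y)$, which is $\cW_1$-Lipschitz. It also applies to $F=D_xU(t,x,\cdot)$, because $D_xD_mU$ is bounded and continuous.

The mean of $\rho_n(\hb(x,\cdot,y))$ is $o(n^{-1/2})$ by assumption. The mean of $\rho_n(D_xU(t,x,\cdot))$ is $DQ_n(x)$, where $Q_n(x)=\E U(t,x,m^n_{\bm\xi})-U(t,x,m)$. Since $D^2_mU$ is bounded, \eqref{eq:swap} gives $|Q_n|\le CM/n$. Since $D^2_xU$ is bounded and continuous, $D^2Q_n$ is bounded and tends to $0$ locally uniformly. Taylor's formula with step $R/\sqrt n$ gives, for every $R>0$,
\[
\sqrt n\,|DQ_n(x)|\le\frac{CM}R+R\sup_{|x'-x|\le R/\sqrt n}|D^2Q_n(x')| .
\]
Taking $R=\sqrt M$ bounds the left-hand side by $C\sqrt M$. Letting $n\to\infty$ and then $R\to\infty$ shows that it tends to $0$.

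The assertion thus holds for $\hb(x,\cdot,y)$ and for $D_xU(t,x,\cdot)$. Let $y=D_xU(t,x,m)$ and $y_n=D_xU(t,x,m^n_{\bm\xi})$. Then $n|y_n-y|^2$ is uniformly integrable, with mean at most $CM$. Moreover,
\[
\hb(x,m^n_{\bm\xi},y_n)-\hb(x,m^n_{\bm\xi},y)=\big(D_y\hb(x,m,y)+o_{\PP}(1)\big)(y_n-y),
\]
where the $o_{\PP}(1)$ term is bounded. The assertion for $\tb$ follows.
\end{proof}

The function $\tb$ is Lipschitz in $(x,m)$, so $G_t(x,v)=\delta\tb(t,x,\mu_t,v)$ is uniformly Lipschitz in $v$ and is a kernel. Apply the lemma conditionally on $W$ and $\hX^i_t$, after replacing $\hX^i_t$ in $\hm^n_t$ by a conditionally independent copy. The replacement costs $O(1/n)$ in $L^2$. By dominated convergence,
\begin{equation}\label{eq:iid}
\sum_i\E\int_0^T\big|\tb(t,\hX^i_t,\hm^n_t)-\beta_t(\hX^i_t)-\la\hm^n_t,G_t(\hX^i_t,\cdot)\ra\big|^2dt\to0 .
\end{equation}
Put $e^i_t=|Z^i_t-D_xU(t,X^i_t,m^n_t)|+|\tb(t,\hX^i_t,\hm^n_t)-\beta_t(\hX^i_t)|$. By \eqref{eq:DLR} and \eqref{eq:iid}, $\sum_i\E\int_0^T|e^i_t|^2dt\le C$. Furthermore,
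\[
|\theta^i_t|\le C\Big(e^i_t+|X^i_t-\hX^i_t|+\frac1n\sum_j|X^j_t-\hX^j_t|\Big),\qquad |X^i_t-\hX^i_t|\le C\int_0^t|\theta^i_r|dr .
\]
Gronwall's inequality gives $\mathcal E_T\le C$. By \eqref{eq:contig}, the sum of integrals in \eqref{eq:iid} tends to zero in probability also when evaluated at $\bX$. With \eqref{eq:DLR}, this proves \eqref{eq:crit}, and Proposition \ref{pr:transfer} applies. \qed

\section{Proof of the stability criteria}\label{se:criteria}

We prove the three parts of Theorem \ref{th:criteria} in turn.

\subsection{Lipschitz master fields}
The induction follows the scheme of \cite{MZ}. We claim that
\begin{equation}\label{eq:vU}
|v^{n,i}(t,\bx)-U(t,x_i,m^n_{\bx})|\le C\gamma_n(m^n_{\bx}).
\end{equation}
This is trivial at $t=T$. Suppose that it holds at time $t$ with constant $C_t$. Let $L$ be the Lipschitz constant of $U$, take $h$ from Lemma \ref{le:forward} with $p=2$, and let $s\in[t-h,t)$. Apply that lemma to the equilibrium from $(s,m^n_{\bx})$, with a single step and $e_1=C_t\gamma_n(m^n_t)$. Here $\varrho_s=\gamma_n(m^n_{\bx})$. Also,
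\[
\gamma_n(m^n_t)\le\gamma_n(m^n_{\bx})+\frac2{nR_n}\sum_i|X^i_t-x_i-\sigma_0(W_t-W_s)| ,
\]
and the summands are bounded in $L^2$ by \eqref{eq:zero}. Hence $\|e_1\|_2\le CC_t\gamma_n(m^n_{\bx})$, and \eqref{eq:vU} holds at time $s$. As $h$ does not depend on $C_t$, finitely many steps prove the claim.

For the equilibrium from $(0,\mu_0)$ we have $\gamma_n(m^n_{\bx})\le2\dd(m^n_{\bx},\mu_s)+Cn^{-\kappa}$. So \eqref{eq:vU} implies \eqref{eq:calm}, and Corollary \ref{co:equiv} proves (a).

\subsection{Monotone games}
The construction is standard \cite{CDLL,CD,MZ}. We include it because our hypotheses and our metric differ from those in these references.

\textbf{Step 1: the Hamilton--Jacobi equation.} Fix any field of measures and any terminal field bounded in $W^{2,\infty}$. Then \eqref{eq:HJ} is locally solvable in $W^{2,\infty}$, as in Lemma \ref{le:Ric}. The difference $u(\cdot+z)-u$ solves a linear equation with a bounded drift and a source of size at most $C|z|(1+\|Du_t\|_{0,\infty})$. By Lemma \ref{le:Ito} and Gronwall's inequality, $Du$ is bounded a priori. By \eqref{eq:smooth}, so are $u$ and $D^2u$. The solution is therefore global, with a $W^{2,\infty}$ bound that does not depend on the measures.

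\textbf{Step 2: an a priori bound.} Let $(\mu,u)$ and $(\mu',u')$ be equilibria from $(s,m)$ and $(s,m')$. Put $\overline u=u-u'$, and take expectations under $\E_{s,w}$. Apply Lemma \ref{le:Ito} to $\overline u$ along each of the two equilibrium processes, and subtract. Concavity of $H_0$ and monotonicity give
\[
c\,\E\int_s^T\la\mu_t+\mu'_t,|D\overline u_t|^2\ra dt\le\la m-m',\overline u_s\ra\le C\|\overline u_s\|_{1,\infty}\,\dd(m,m').
\]
Coupling the two processes gives
\[
\sup_t\E\,\dd(\mu_t,\mu'_t)\le C\dd(m,m')+C\,\E\int_s^T\la\mu_t,|D\overline u_t|\ra dt .
\]
Finally, \eqref{eq:HJ}, \eqref{eq:smooth} and Gronwall's inequality for $\E\|\overline u_t\|_{1,\infty}$ give $\|\overline u_s\|_{1,\infty}\le C\sup_t\E\,\dd(\mu_t,\mu'_t)$. Together, the three bounds yield
\begin{equation}\label{eq:LL}
\|\overline u_s\|_{1,\infty}\le L\,\dd(m,m'),
\end{equation}
with $L$ independent of $s$.

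\textbf{Step 3: continuation.} Suppose that $U$ has been constructed on $[t,T]$. On $[s,t]$, map a field of measures $\nu$ to the solution of the Hamilton--Jacobi equation with terminal value $U(t,\cdot,\nu_t)$, and then to the marginals of \eqref{eq:MKV} started from $(s,m)$. By \eqref{eq:LL} and \eqref{eq:smooth}, this map is a contraction for $\sup_{r,w}\dd(\nu_r(w),\nu'_r(w))$ when $t-s\le h$. Here $h$ depends only on $L$ and on the bound of Step 1.

The fixed point is Lipschitz in $m$, and depends only on the increments of $w$ after time $s$. So $U(s,\cdot,m):=u_s$ is deterministic. By uniqueness of the fixed point, $u_r=U(r,\cdot,\mu_r)$ for $r\in[s,t]$. Concatenation with the equilibria from time $t$ gives equilibria on $[s,T]$, to which Steps 1 and 2 apply with the same constants. Finitely many steps prove (b).

\subsection{Linear stability}
Assumption S implies linear stability, by Proposition \ref{pr:improve}. It implies $\Pi(r,\rho)\le L^2\rho^2/r^2$, by Markov's inequality.

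Conversely, let $K$ exist on $[0,T]$, start from $(s,w,\bx)$, and put $\mathsf D=\sup_{t\ge s}\|\dd_t\|_2$. We have
\[
|b^i_t-\beta_t(\hX^i_t)|\le|\theta^i_t-a^i_t|+C\dd_t+C|X^i_t-\hX^i_t| .
\]
Gronwall's inequality, \eqref{eq:hat}, \eqref{eq:main1} and Lemma \ref{le:rem}(a) give, for any $r>0$,
\[
\mathsf D\le C\Big(\dd(m^n_{\bx},\mu_s)+n^{-\kappa}+\omega(r)\mathsf D+\sup_{t\ge s}\PP(\dd_t>r)^{1/2}\Big).
\]
Fix $r$ with $C\omega(r)\le1/2$. If $\Pi(r,\rho)=O(\rho^2)$, there is $L$ such that, for every $\rho\in(0,1]$, the supremum of $\mathsf D$ over starting points with $\dd(m^n_{\bx},\mu_s)\le\rho$ has upper limit at most $L\rho$. Letting $\rho$ range over finer and finer finite grids gives Assumption S. This proves (c). \qed

\section{Examples}\label{se:examples}

We prove Theorem \ref{th:examples}.

\subsection{Description of the model}
Let $d=1$ and $\sigma=1$, with no common noise. Let $H=H_0(y)$ be smooth and concave, equal to $-y^2/2$ on $[-1,1]$, and affine on each of the half-lines $|y|\ge2$. This is the Hamiltonian of the problem with $b=a\in H_0'(\R)$ and $f(a)=\sup_y(H_0(y)-ay)$. Take
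\[
g(x,m)=-\Gamma(\la m,\sin\ra)\sin x,
\]
where $\Gamma$ is smooth and $|\Gamma|\le1$, and let $\mu_0$ be a Dirac mass. The drift $\hb=H_0'$ is bounded, $\widehat f$ is Lipschitz, and Assumptions N and D hold.

Put $\ell(\tau,x,\lambda)=\log\E\,e^{\lambda\sin(x+B_\tau)}$, so that $|\partial_x\ell|\le|\lambda|$. For the terminal cost $-\lambda\sin x$ with $|\lambda|\le1$, the Hopf--Cole formula gives $u_t=-\ell(T-t,\cdot,\lambda)$. The optimal process has drift $\partial_x\ell$, and is Brownian motion tilted by $e^{\lambda\sin X_T}$. Given $X_t=x$, the variable $\sin X_T$ thus has mean $\partial_\lambda\ell(T-t,x,\lambda)$ and variance $\partial^2_\lambda\ell(T-t,x,\lambda)$. The equilibria from $(t,m)$ correspond exactly to the solutions of
\begin{equation}\label{eq:fix}
\lambda=\Gamma\big(\la m,\partial_\lambda\ell(T-t,\cdot,\lambda)\ra\big).
\end{equation}

\subsection{Uniqueness does not imply the CLT}
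\textbf{Step 1: the game.} Let
\[
c=\max\big\{(1-\lambda^2)\,\partial^2_\lambda\ell(\tau,x,\lambda):\ \tau\in[0,1],\ x\in\R,\ |\lambda|\le1\big\}>0 .
\]
Let $(T,x_*,\lambda_*)$ be a maximizer with $T$ as small as possible. Then $T>0$ and $|\lambda_*|<1$. Take $\mu_0=\delta_{x_*}$ and
\[
\Gamma(r)=\tanh\frac{r-r_0}c,\qquad r_0=\partial_\lambda\ell(T,x_*,\lambda_*)-c\operatorname{artanh}\lambda_* .
\]
Equation \eqref{eq:fix} becomes $J(t,m,\lambda)=0$, where
\[
J(t,m,\lambda)=r_0+c\operatorname{artanh}\lambda-\la m,\partial_\lambda\ell(T-t,\cdot,\lambda)\ra .
\]
By the choice of $c$, we have $\partial_\lambda J\ge0$. The function $J(t,m,\cdot)$ is analytic and maps $(-1,1)$ onto $\R$, so it is strictly increasing. It therefore has a unique zero $\Lambda(t,m)$, which is continuous in $(t,m)$, and $\Lambda(0,\mu_0)=\lambda_*$. Thus the equilibrium is unique from every $(t,m)$, and $\Lambda$ is constant along each equilibrium.

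\textbf{Step 2: the game after a time $t_0>0$.} By minimality of $T$, the derivative $\partial_\lambda J$ is bounded away from zero for $t\in[t_0,T]$. There $\Lambda$ is smooth with bounded derivatives, and
\[
D_m\Lambda(t,m,v)=\frac{\partial_x\partial_\lambda\ell(T-t,v,\Lambda)}{\partial_\lambda J(t,m,\Lambda)} .
\]
Hence $U(t,x,m)=-\ell(T-t,x,\Lambda(t,m))$ satisfies Assumption M on $[t_0,T]$, and \eqref{eq:DLR} holds on that interval. Constancy along equilibria means that $\partial_t\Lambda+\la m,\tb\,D_m\Lambda+\frac12D_vD_m\Lambda\ra=0$. So It\^o's formula and \eqref{eq:DLR} give, for $t\ge t_0$,
\begin{equation}\label{eq:Lambda}
\Lambda(t,m^n_t)-\Lambda(t_0,m^n_{t_0})=\frac1n\sum_i\int_{t_0}^tD_m\Lambda(r,m^n_r,X^i_r)\,dB^i_r+O_{L^2}(1/n).
\end{equation}

\textbf{Step 3: the LLN.} The drifts are bounded, so $\E\,\dd(m^n_{t_0},\mu_0)\le C\sqrt{t_0}$. In \eqref{eq:Lambda}, let $n\to\infty$ and then $t_0\to0$. By continuity of $\Lambda$, we get $\Lambda(t,m^n_t)\to\lambda_*$ in probability for each $t>0$. With \eqref{eq:DLR}, this gives $\frac1n\sum_i\E\int_0^T|\theta^i_t|dt\to0$. Comparison with $\widehat{\bX}$ yields $\dd_t\to0$ in probability.

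\textbf{Step 4: the fluctuations.} Let $X$ be the equilibrium process, and put $V(t)=\partial_\lambda J(t,\mu_t,\lambda_*)$. Since $c/(1-\lambda_*^2)=\Var(\sin X_T)$,
\begin{align*}
V(t)&=\Var(\sin X_T)-\E\Var(\sin X_T\,|\,X_t)=\Var\E[\sin X_T\,|\,X_t]\\
&=\int_0^t\big\la\mu_r,|\partial_x\partial_\lambda\ell(T-r,\cdot,\lambda_*)|^2\big\ra dr .
\end{align*}
By Step 3, the bracket at time $T$ of $\sqrt n$ times the martingale in \eqref{eq:Lambda} converges in probability to
\[
\Sigma^2(t_0)=\int_{t_0}^T\frac{V'(r)}{V(r)^2}dr=\frac1{V(t_0)}-\frac1{V(T)} .
\]
Conditionally on $\cF_{t_0}$, the variable $\sqrt n(\Lambda(T,m^n_T)-\Lambda(t_0,m^n_{t_0}))$ is therefore asymptotically $N(0,\Sigma^2(t_0))$. Hence, for every $R$,
\[
\limsup_n\PP\big(\sqrt n\,|\Lambda(T,m^n_T)-\lambda_*|\le R\big)\le\frac{R}{\Sigma(t_0)} .
\]
The right-hand side tends to $0$ with $t_0$, because $V(0)=0$. Finally, $\Lambda(T,m)=\Gamma(\la m,\sin\ra)$ and $\Gamma$ is Lipschitz, so $|\la S^n_T,\sin\ra|\to\infty$ in probability. This proves (a).

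\subsection{A CLT without global uniqueness}
Let $\mu_0=\delta_0$ and $|\Gamma(r)|\le|r|\wedge1$. Then $u=0$ and $\mu_t=N(0,t)$ form an equilibrium, and
\[
|\Delta^i_T|\le|\la m^n_T-\mu_T,\sin\ra|\le2\dd_T .
\]
The step $h$ of Lemma \ref{le:forward}, for $p=L=2$ and $T\le1$, does not depend on $\Gamma$. Fix $T\le h\wedge1$. A single application of that lemma then gives Assumption S for every such $\Gamma$.

The smooth map $\lambda\mapsto\partial_\lambda\ell(T,\pi/2,\lambda)$ has a positive derivative, and equals $e^{-T/2}$ at $\lambda=0$. Choose $\Gamma$ to coincide with its inverse near $e^{-T/2}$. This is compatible with $|\Gamma(r)|\le|r|\wedge1$, because the inverse vanishes at that point. Every small $\lambda$ then solves \eqref{eq:fix} for $(t,m)=(0,\delta_{\pi/2})$, which proves (b). \qed

\begin{thebibliography}{99}
\bibitem{AL} M. Arnese and D. Lacker, \emph{Sharp propagation of chaos for mean field Langevin dynamics, control, and games}, arXiv:2603.10988 (2026).
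\bibitem{BC} E. Bayraktar and A. Cohen, \emph{Analysis of a finite state many player game using its master equation}, SIAM J. Control Optim. 56 (2018).
\bibitem{BrC} A. Briani and P. Cardaliaguet, \emph{Stable solutions in potential mean field game systems}, NoDEA 25 (2018).
\bibitem{BW} A. Budhiraja and R. Wu, \emph{Some fluctuation results for weakly interacting multi-type particle systems}, Stochastic Process. Appl. 126 (2016).
\bibitem{CDLL} P. Cardaliaguet, F. Delarue, J.-M. Lasry and P.-L. Lions, \emph{The master equation and the convergence problem in mean field games}, Ann. of Math. Studies 201, Princeton, 2019.
\bibitem{CJMS} P. Cardaliaguet, J. Jackson, N. Mimikos-Stamatopoulos and P. E. Souganidis, \emph{Sharp convergence rates for mean field control in the region of strong regularity}, arXiv:2312.11373 (2023).
\bibitem{CD} R. Carmona and F. Delarue, \emph{Probabilistic theory of mean field games with applications I, II}, Springer, 2018.
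\bibitem{CP} A. Cecchin and G. Pelino, \emph{Convergence, fluctuations and large deviations for finite state mean field games via the master equation}, Stochastic Process. Appl. 129 (2019).
\bibitem{DLR} F. Delarue, D. Lacker and K. Ramanan, \emph{From the master equation to mean field game limit theory: a central limit theorem}, Electron. J. Probab. 24 (2019). Numbering refers to arXiv:1804.08542.
\bibitem{DM} C. Dellacherie and P.-A. Meyer, \emph{Probabilities and potential B}, North-Holland, 1982.
\bibitem{HMC} M. Huang, R. Malham\'e and P. Caines, \emph{Large population stochastic dynamic games: closed-loop McKean--Vlasov systems and the Nash certainty equivalence principle}, Commun. Inf. Syst. 6 (2006).
\bibitem{JW} P.-E. Jabin and Z. Wang, \emph{Quantitative estimates of propagation of chaos for stochastic systems with $W^{-1,\infty}$ kernels}, Invent. Math. 214 (2018).
\bibitem{JT} B. Jourdain and A. Tse, \emph{Central limit theorem over non-linear functionals of empirical measures with applications to the mean-field fluctuation of interacting diffusions}, Electron. J. Probab. 26 (2021).
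\bibitem{Lacker} D. Lacker, \emph{On the convergence of closed-loop Nash equilibria to the mean field game limit}, Ann. Appl. Probab. 30 (2020).
\bibitem{LL} J.-M. Lasry and P.-L. Lions, \emph{Mean field games}, Jpn. J. Math. 2 (2007).
\bibitem{MZ} C. Mou and J. Zhang, \emph{Wellposedness of second order master equations for mean field games with nonsmooth data}, Mem. Amer. Math. Soc. (2024); arXiv:1903.09907.
\bibitem{ST} T. Shiga and H. Tanaka, \emph{Central limit theorem for a system of Markovian particles with mean field interactions}, Z. Wahrsch. Verw. Gebiete 69 (1985).
\bibitem{SY} M. Shkolnikov and L. C. Yeung, \emph{Universal central limit theorem for non-exchangeable interacting diffusions}, arXiv:2607.07598 (2026).
\bibitem{Sz} A.-S. Sznitman, \emph{Nonlinear reflecting diffusion process, and the propagation of chaos and fluctuations associated}, J. Funct. Anal. 56 (1984).
\bibitem{WZZ} Z. Wang, X. Zhao and R. Zhu, \emph{Gaussian fluctuations for interacting particle systems with singular kernels}, Arch. Ration. Mech. Anal. 247 (2023).
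\end{thebibliography}

\end{document}
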